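\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Cohomological dimension of Stein varieties]{Cohomological dimension and boundary divisors of Stein algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complex algebraic variety of dimension $n\geq 3$ whose underlying complex space is Stein has algebraic cohomological dimension at most $n-2$. The variety need not be smooth or quasi-projective, and the bound is attained for $n=3$ and $n=4$. For a Stein Zariski open subset of a projective manifold of dimension at least three, we also show that its irreducible complete intersection surfaces are affine, and that every formal rational function along its boundary is rational.
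\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $U$ be a complex algebraic variety of dimension $n$. Its cohomological dimension $\cd(U)$ is the largest integer $i$ such that $H^i(U,\mathcal F)\neq 0$ for some coherent algebraic sheaf $\mathcal F$. It vanishes exactly when $U$ is affine, while the same number formed with coherent analytic sheaves vanishes exactly when $U$ is Stein. Serre observed that these two conditions are different. The moduli space $W$ of rank one connections on an elliptic curve is identified with $(\CC^*)^2$ by the monodromy map, so it is Stein, but all regular functions on $W$ are constant.

The problem of comparing the two cohomology theories on a non-complete variety was raised by Hartshorne (see \cite[Chapter VI]{Ha2} and \cite{Ha3}), and the case of surfaces was studied by Umemura \cite{Um}. Its first instance is to decide how large $\cd(U)$ can be when $U$ is Stein. Lichtenbaum's theorem \cite{Kl} gives $\cd(U)\leq n-1$, simply because $U$ is not complete, and Serre's surface attains this value. To the best of our knowledge, no better general bound was known.

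Our main result, Theorem \ref{Thm: cd}, says that the value $n-1$ never occurs again:
\[
\cd(U)\,\leq\, n-2\qquad\text{for every Stein variety $U$ of dimension $n\geq 3$.}
\]
Nothing is assumed about the singularities of $U$ or about its boundary. Products of copies of $W$ and of the affine line realize the value $\lfloor n/2\rfloor$. Hence the largest cohomological dimension of a Stein variety is exactly $\lfloor n/2\rfloor$ for $n\leq 4$ (Corollary \ref{Cor: maximum}). For $n\geq 5$ we do not determine the maximum; we only place it between $\lfloor n/2\rfloor$ and $n-2$.

The theorem is deduced from a positivity property of the boundary. By a theorem of Goodman \cite{Go}, the boundary of an affine variety supports an ample divisor after a suitable blow-up. H\"oring and Peternell asked for criteria for the complement of an irreducible hypersurface $D$ in a compact manifold $X$ to be Stein \cite[Problem 1.5]{HP}. For projective $X$ and holomorphically convex $X\setminus D$, they noted that
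\begin{equation}\label{eq: HP}
D^2\cdot H_1\cdots H_{n-2}\,\geq\, 0
\end{equation}
for all nef divisors $H_j$ \cite[Lemma 3.6]{HP}. They also proved that the normal bundle of $D$ is pseudoeffective when $D$ is smooth and $X\setminus D$ is Stein, and that it need not be nef \cite[Theorem 1.6, Proposition 1.4]{HP}. We allow $D=D_1+\cdots+D_r$ to be singular and reducible. Suppose that $X\setminus D$ is holomorphically convex, with Remmert reduction of dimension at least three. For any ample $H_1,\ldots,H_{n-2}$, Theorem \ref{Thm: positivity} produces an effective divisor $G$ with support $D$ such that
\[
G\cdot D_i\cdot H_1\cdots H_{n-2}\,>\,0\qquad\text{for all } i.
\]
In particular, \eqref{eq: HP} is then strict.

This has two further consequences. First, when $X\setminus D$ is Stein, every irreducible complete intersection surface in $X$ is affine away from $D$ (Corollary \ref{Cor: affine sections}). For quasi-affine Stein varieties, all closed surfaces are known to be affine (see \cite{Br}), although the varieties themselves need not be affine, as Neeman showed in \cite{Ne}; criteria for a Stein variety to be affine can be found in \cite{Ne} and \cite{Zh}. Secondly, the boundary is G3 in the sense of Hironaka and Matsumura \cite{HM}, which means that all formal rational functions along it are rational (Theorem \ref{Thm: G3}). Both statements are optimal in every dimension. The first fails for complete intersection threefolds, and the second fails when the Remmert reduction is a surface.

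The Stein condition enters the proofs only through the vanishing of singular cohomology above the middle degree. So Theorem \ref{Thm: cd} also holds for the varieties that satisfy the conclusion of Artin's vanishing theorem for constructible sheaves. Lyubeznik had conjectured that the \'etale cohomological dimension of $U$ is at least $n+\cd(U)$ \cite{Ly}. This would force such varieties to be affine, which is false for $W$; see \cite{TV} for a recent discussion. Our result shows that topological vanishing does nevertheless restrict coherent cohomology.

The paper is arranged as follows.

Section \ref{section: surfaces} isolates the topological hypothesis and applies it to open surfaces. The intersection matrix of the boundary of such a surface is never negative definite.

Section \ref{section: positivity} contains the main step, which takes place on a threefold. We regard the largest eigenvalue of the matrix $(D_i\cdot D_j\cdot H)$ as a function of the polarization $H$. It is nonnegative, so each of its zeros is a critical point. Together with the Hodge index theorem, this produces a boundary divisor that is numerically trivial along the whole boundary. Such a divisor is incompatible with the vanishing of the fourth cohomology.

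Section \ref{section: vanishing} gives the bound on the cohomological dimension and the result on formal functions. For the latter, we bound a transcendence degree by counting sections in the graded pieces of the filtration by order of vanishing, following \cite{Ha1}.

Section \ref{section: examples} consists of the examples that show the optimality of the results.

\section{The boundary of an open surface}\label{section: surfaces}

A variety is an integral separated scheme of finite type over $\CC$. Cohomology with coefficients in $\QQ$, or in a constructible sheaf of $\QQ$-vector spaces, is taken in the classical topology. Cohomology of quasi-coherent sheaves is taken in the Zariski topology.

\subsection{Admissible maps}

Let $Y$ be a variety, and let
\[
\pi\,\colon\, Y\,\longrightarrow\, R
\]
be a proper holomorphic map to a reduced complex space. Given a smooth quasi-projective variety $Z$ and a proper morphism $f\colon Z\to Y$, denote by
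\begin{equation}\label{eq: Stein factorization}
Z\,\xrightarrow{\ g_Z\ }\, R_Z\,\longrightarrow\, R
\end{equation}
the Stein factorization of $\pi\circ f$. So $R_Z$ is normal and irreducible, $g_Z$ is proper and surjective with connected fibers, and $R_Z\to R$ is finite.

\begin{Def}\label{Def: admissible}
The map $\pi$ is \emph{admissible} if $H^{d+1}(R_Z,\QQ)=0$ for every such $f$, where $d=\dim R_Z$.
\end{Def}

If $\pi$ is admissible, then so is each $\pi\circ f$.

\begin{Def}
A variety $U$ \emph{satisfies Artin vanishing} if $H^i(U,\mathcal G)=0$ for every algebraically constructible sheaf $\mathcal G$ and every $i>\dim\operatorname{supp}\mathcal G$.
\end{Def}

In the terminology of \cite{Lo}, these are the varieties of cohomological excess zero, for sheaves of $\QQ$-vector spaces.

\begin{Lem}\label{Lem: two cases}
The map $\pi$ is admissible in each of the following cases:
\begin{enumerate}
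\item $R$ is a Stein space;
\item $R$ is a variety satisfying Artin vanishing, and $\pi$ is algebraic.
\end{enumerate}
\end{Lem}

\begin{proof}
In the first case $R_Z$ is Stein, being finite over $R$. A Stein space of dimension $d$ has the homotopy type of a CW complex of dimension at most $d$ \cite{Ham}. In the second case $\rho\colon R_Z\to R$ is a finite morphism of varieties. We have $H^{d+1}(R_Z,\QQ)=H^{d+1}(R,\rho_*\QQ)$, and the support of $\rho_*\QQ$ has dimension $d$.
\end{proof}

\begin{Lem}\label{Lem: no curves}
If $\pi$ is admissible, then no $R_Z$ contains a compact curve. In particular, $g_Z$ contracts every complete curve in $Z$.
\end{Lem}

\begin{proof}
Let $\Gamma\subset R_Z$ be an irreducible compact curve. The compact analytic set $g_Z^{-1}(\Gamma)$ is projective by Chow's theorem, so it contains an irreducible curve that maps onto $\Gamma$. Let $Z'$ be the normalization of this curve. The map $Z'\to R$ is finite, hence $R_{Z'}=Z'$. This contradicts admissibility, because $H^2(Z',\QQ)\neq 0$.
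\end{proof}

\subsection{The intersection matrix of the boundary}\label{subsection: surface}

In this subsection $\pi$ is admissible, $S$ is a smooth projective surface, $C\subset S$ is a reduced effective divisor (possibly zero), and
\[
f\,\colon\, S\setminus C\,\longrightarrow\, Y
\]
is a proper morphism such that the image of $\pi\circ f$ has dimension two. Denote the first map in \eqref{eq: Stein factorization} by $g\colon S\setminus C\to V$. It is an isomorphism over the complement of a discrete subset of the normal surface $V$.

\begin{Prop}\label{Prop: surface}
The following statements hold.
\begin{enumerate}
\item The curve $C$ is nonempty and connected.
\item The intersection matrix of the components of $C$ is not negative definite.
\item Any finite set of irreducible complete curves in $S\setminus C$ has a negative definite intersection matrix.
\end{enumerate}
\end{Prop}

\begin{proof}
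(1) If $C$ were empty, then $g$ would contract all curves on $S$ by Lemma \ref{Lem: no curves}, which is absurd. The sheaf $R^qg_*\QQ$ has discrete support for $q>0$, and it vanishes for $q>2$. Since $H^3(V,\QQ)=0$, the Leray spectral sequence gives $H^3(S\setminus C,\QQ)=0$. By Poincar\'e duality, the last term of the exact sequence
\[
H^0(S,\QQ)\,\longrightarrow\, H^0(C,\QQ)\,\longrightarrow\, H^1_c(S\setminus C,\QQ)
\]
vanishes. So $C$ is connected.

(2) Suppose that the matrix is negative definite. By Artin's contraction theorem \cite[Corollary 6.12]{Ar}, there is a proper morphism $S\to\overline S$ to a normal algebraic space which contracts $C$ to a point $x$ and is an isomorphism elsewhere.

Take a connected affine \'etale neighborhood $(N_0,y)$ of $x$. It is normal, hence integral. Choose $u\in\cO(N_0)$ such that $u(y)\neq 0$ and $u$ has a simple zero along some prime divisor. The double cover $N$ of $\{u\neq0\}\subset N_0$ defined by $t^2=u$ is integral and \'etale over $\overline S$, and it has at least two points over $x$. By Zariski's main theorem, $N$ is an open subspace of the normalization $\overline S'$ of $\overline S$ in the field $\CC(N)$.

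Let $S'$ be a projective resolution of the normalization of $S$ in $\CC(N)$, with projection $h\colon S'\to S$. The induced surjection $S'\to\overline S'$ maps $h^{-1}(C)$ onto the fiber of $\overline S'$ over $x$, which is a finite set with at least two elements. So the divisor $h^{-1}(C)$ is disconnected. This contradicts (1) for the proper morphism $f\circ h\colon S'\setminus h^{-1}(C)\to Y$.

(3) These curves are contracted by $g$, by Lemma \ref{Lem: no curves}. Curves contracted by a proper bimeromorphic map of surfaces have a negative definite intersection matrix \cite{Gr}.
\end{proof}

We will use the Perron--Frobenius theorem in the following form. Let $M=(m_{ij})$ be a real symmetric matrix with $m_{ij}\geq 0$ for $i\neq j$, and assume that the graph joining $i$ to $j$ whenever $m_{ij}>0$ is connected. Then the largest eigenvalue of $M$ is simple, and it has an eigenvector with positive entries. If this eigenvalue is positive, then rational approximation gives a vector $v$ of positive integers such that all entries of $Mv$ are positive.

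\begin{Prop}\label{Prop: affine image}
Assume that $\pi$ is a morphism of varieties, and that some divisor supported on $C$ has positive self-intersection. Then the image of $\pi\circ f$ is an affine closed subvariety of $R$.
\end{Prop}

\begin{proof}
Since $C$ is connected, the Perron--Frobenius theorem gives an effective divisor $G$ with support $C$ which has positive degree on each component of $C$. So $\cO_G(G)$ is ample, and therefore a multiple of $G$ is base point free \cite[Example 1.2.30]{La}. As $G^2>0$, we get a birational morphism $S\to S_0$ to a normal projective surface, such that a multiple of $G$ is the pullback of an effective ample divisor. Its restriction is a proper birational morphism $g_0\colon S\setminus C\to V_0$ to a normal affine surface.

Each of the morphisms $g$ and $g_0$ has connected fibers and contracts exactly the complete curves in $S\setminus C$. So they have the same fibers. Both $V$ and $V_0$ carry the quotient Zariski topology and the direct image of $\cO_{S\setminus C}$, hence $V\cong V_0$. The image of $\pi\circ f$ is thus the image of an affine variety under a finite morphism, and it is affine by Chevalley's theorem.
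\end{proof}

\section{Positivity of the boundary divisor}\label{section: positivity}

Throughout this section, $X$ is a smooth projective variety of dimension $n\geq3$, and $D=D_1+\cdots+D_r$ is a reduced effective divisor on $X$ with prime components $D_i$. We fix an admissible map
\begin{equation}\label{eq: setting}
\pi\,\colon\, X\setminus D\,\longrightarrow\, R\qquad\text{with}\qquad\dim\pi(X\setminus D)\,\geq\, 3 .
\end{equation}
For example, $X\setminus D$ may be holomorphically convex, with a Remmert reduction $\pi$ of dimension at least three.

Let $d\in\{2,3\}$, and fix $n-d$ very ample linear systems on $X$. A complete intersection $T$ of members of these systems will be called \emph{good} if
\begin{itemize}
\item $T$ is smooth and irreducible of dimension $d$, and the $D_i\cap T$ are distinct prime divisors on $T$;
\item $\pi|_{T\setminus D}$ is an immersion at some point.
\end{itemize}
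By Bertini's theorems, the first condition holds on a dense Zariski open subset of the parameter space. The second holds on a nonempty subset which is open in the classical topology, because $\pi$ has rank at least three at a general point. So good complete intersections exist, and they can be chosen inside any given dense Zariski open subset of the parameter space.

\subsection{Variation of the polarization on a threefold}

In this subsection $n=3$. For a $\QQ$-divisor $N$ on $X$, define the symmetric matrix
\[
M(N)\,:=\,(D_i\cdot D_j\cdot N)_{1\leq i,j\leq r},
\]
which depends linearly on $N$, and let $\lambda(N)$ be its largest eigenvalue. For each $j$, let $\iota_j\colon\widetilde D_j\to X$ be the morphism given by a projective resolution of $D_j$.

\begin{Lem}\label{Lem: nonnegative}
The divisor $D$ is nonzero. For every ample $\QQ$-divisor $H$, the eigenvalue $\lambda(H)$ is simple and nonnegative, and it has an eigenvector with positive entries.
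\end{Lem}

\begin{proof}
Take a good surface $S$ in a very ample system $|mH|$. The intersection matrix of the curves $D_i\cap S$ on $S$ is $m\,M(H)$. Now apply Proposition \ref{Prop: surface}(1), (2) and the Perron--Frobenius theorem.
\end{proof}

\begin{Lem}\label{Lem: flat}
Suppose that $\lambda(H)=0$ for some ample divisor $H$. Then there is a divisor $B=\sum_i b_iD_i$, with all $b_i>0$, such that the class of $\iota_j^*B$ in $H^2(\widetilde D_j,\QQ)$ vanishes for every $j$.
\end{Lem}

\begin{proof}
By Lemma \ref{Lem: nonnegative}, the kernel of the integral matrix $M(H)$ is spanned by a vector $b=(b_i)$ of positive integers. Put $B=\sum_i b_iD_i$, and fix $j$. The equality $M(H)b=0$ gives
\begin{equation}\label{eq: first}
\iota_j^*B\cdot\iota_j^*H\,=\,B\cdot H\cdot D_j\,=\,0 .
\end{equation}

For real $t$, let $\mu(t)$ be the largest eigenvalue of $M(H)+t\,M(D_j)$. Since $\mu(0)=0$ is a simple eigenvalue, $\mu$ is differentiable at $0$, and
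\[
\mu'(0)\,=\,\frac{b^{\mathsf T}M(D_j)\,b}{b^{\mathsf T}b}\,=\,\frac{B^2\cdot D_j}{b^{\mathsf T}b}.
\]
For all small rational numbers $t$, of either sign, $H+tD_j$ is ample. So $\mu(t)=\lambda(H+tD_j)\geq0$ by Lemma \ref{Lem: nonnegative}. It follows that $\mu'(0)=0$, that is,
\begin{equation}\label{eq: second}
(\iota_j^*B)^2\,=\,B^2\cdot D_j\,=\,0 .
\end{equation}

We have $(\iota_j^*H)^2>0$. By the Hodge index theorem, the intersection form is negative definite on the orthogonal complement of $\iota_j^*H$ in $H^{1,1}(\widetilde D_j,\mathbb R)$. Hence \eqref{eq: first} and \eqref{eq: second} imply that the class of $\iota_j^*B$ is zero.
\end{proof}

\begin{Lem}\label{Lem: H4}
There are only finitely many irreducible complete surfaces $Z_1,\ldots,Z_s$ in $X\setminus D$. The matrix $(Z_k\cdot Z_l\cdot H)_{k,l}$ is negative definite for every ample divisor $H$, and the restriction map
\[
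H^4(X\setminus D,\QQ)\,\longrightarrow\,\bigoplus_{k=1}^s H^4(Z_k,\QQ)
\]
is injective.
\end{Lem}

\begin{proof}
Given finitely many such surfaces, choose a good surface $S\in|mH|$ on which they cut out distinct prime divisors. By Proposition \ref{Prop: surface}(3), the matrix $(Z_k\cdot Z_l\cdot H)$ is negative definite. In particular, the classes of the $Z_k$ are linearly independent in $H^2(X,\QQ)$, which bounds their number.

Let $g\colon X\setminus D\to V$ be the first map in the Stein factorization of $\pi$. It is a proper bimeromorphic map to a normal threefold. So it is an isomorphism over the complement of a closed analytic subset $\Sigma\subset V$ of dimension at most one. By Lemma \ref{Lem: no curves}, the set $\Sigma$ contains no compact curve, and the $Z_k$ are exactly the two-dimensional components of the fibers of $g$. Consider the terms
\[
E_2^{p,q}\,=\,H^p(V,R^qg_*\QQ),\qquad p+q=4,
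\]
of the Leray spectral sequence.

We have $E_2^{4,0}=H^4(V,\QQ)=0$, because $\pi$ is admissible.

For $q>0$, the sheaf $\mathcal G=R^qg_*\QQ$ is analytically constructible and supported on $\Sigma$. Let $\nu\colon\Sigma'\to\Sigma$ be the normalization. Each component of $\Sigma'$ is a point or an open Riemann surface, so a constructible sheaf on $\Sigma'$ has no cohomology in degrees $p\geq2$ \cite[Theorem 10.3.8]{KS}. The kernel and the cokernel of $\mathcal G\to\nu_*\nu^*\mathcal G$ have discrete support, hence $H^p(\Sigma,\mathcal G)=0$ for $p\geq 2$ as well. This gives $E_2^{3,1}=E_2^{2,2}=0$.

Finally, $R^3g_*\QQ$ and $R^4g_*\QQ$ are supported on the finite set $\bigcup_kg(Z_k)$. So $E_2^{1,3}=0$ and $E_2^{0,4}=\bigoplus_kH^4(Z_k,\QQ)$. This proves the last assertion.
\end{proof}

\begin{Prop}\label{Prop: threefold}
We have $\lambda(H)>0$ for every ample divisor $H$.
\end{Prop}

\begin{proof}
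Otherwise $\lambda(H)=0$, and there is a divisor $B$ as in Lemma \ref{Lem: flat}. The matrix in Lemma \ref{Lem: H4} is invertible, so there is a rational linear combination $Z$ of $Z_1,\ldots,Z_s$ such that
\[
H\cdot(H-Z)\cdot Z_k\,=\,0\qquad\text{for all }k
\]
(if $s=0$, take $Z=0$). By the same lemma, the class
\[
\gamma\,:=\,H\cdot(H-Z)\,\in\, H^4(X,\QQ)
\]
restricts to zero on $X\setminus D$.

By a theorem of Deligne \cite[Corollaire 8.2.8]{De}, the kernel of $H^4(X,\QQ)\to H^4(X\setminus D,\QQ)$ is the sum of the images of the Gysin maps $\iota_{j*}$. So $\gamma=\sum_j\iota_{j*}\alpha_j$ with $\alpha_j\in H^2(\widetilde D_j,\QQ)$, and the projection formula gives
\[
B\cdot\gamma\,=\,\sum_j\iota_j^*B\cdot\alpha_j\,=\,0 .
\]
On the other hand, $B$ and $Z$ have disjoint supports, so $B\cdot\gamma=B\cdot H^2>0$. This is a contradiction.
\end{proof}

\subsection{Complete intersection surfaces}

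Now let $n\geq 3$ be arbitrary.

\begin{Thm}\label{Thm: positivity}
Assume that $X\setminus D$ has an admissible map as in \eqref{eq: setting}. Then $D$ is nonzero, and for any ample divisors $H_1,\ldots,H_{n-2}$ on $X$ there is an effective divisor $G$ with support $D$ such that
\[
G\cdot D_i\cdot H_1\cdots H_{n-2}\,>\,0\qquad\text{for }\ i=1,\ldots,r.
\]
In particular, $G^2\cdot H_1\cdots H_{n-2}>0$.
\end{Thm}

\begin{proof}
We may assume that the $H_j$ are very ample. Let $T$ be a good threefold cut out by members of $|H_2|,\ldots,|H_{n-2}|$; if $n=3$, let $T=X$. The restriction of $\pi$ to $T\setminus D$ is admissible, and its image has dimension three. The matrix $M(H_1|_T)$ of the pair $(T,D\cap T)$ is
\[
(D_i\cdot D_j\cdot H_1\cdots H_{n-2})_{i,j}.
\]
By Lemma \ref{Lem: nonnegative} and Proposition \ref{Prop: threefold}, it has an eigenvector with positive entries and positive eigenvalue. Approximate this eigenvector by a rational vector and clear the denominators. The resulting integers are the coefficients of $G$.
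\end{proof}

The complement of a Stein Zariski open subset of $X$ has pure codimension one, by Hartogs' theorem. So the next corollary applies to every smooth projective compactification of a smooth Stein variety.

\begin{Cor}\label{Cor: affine sections}
Assume that $U=X\setminus D$ is Stein and $n\geq3$. Let $H_1,\ldots,H_{n-2}$ be very ample divisors on $X$, and let $S_0\not\subset D$ be an irreducible surface whose cohomology class is a positive multiple of $H_1\cdots H_{n-2}$. Then $S_0\cap U$ is affine.
\end{Cor}

\begin{proof}
The identity map of $U$ is admissible by Lemma \ref{Lem: two cases}. Take $G$ as in Theorem \ref{Thm: positivity}, and let $S\to S_0$ be a projective resolution. The pullback of $G$ to $S$ is supported on the inverse image of $D$, and its self-intersection is $G^2\cdot S_0>0$. Now apply Proposition \ref{Prop: affine image}.
\end{proof}

\begin{Rem}
Take the $H_j$ to be general in their linear systems. Then
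\[
U\setminus H_1,\quad (U\cap H_1)\setminus H_2,\quad\ldots,\quad U\cap H_1\cap\cdots\cap H_{n-2}
\]
are all affine. So the affine stratification number of $U$, in the sense of Roth and Vakil \cite{RV}, is at most $n-2$. For instance, a smooth quasi-projective Stein threefold is the disjoint union of an affine open subset and an affine closed surface.
\end{Rem}

\section{Coherent cohomology and formal functions}\label{section: vanishing}

\subsection{The bound on the cohomological dimension}

In this subsection $U$ is a variety of dimension $n\geq3$ which is Stein or satisfies Artin vanishing. It may be singular, and it need not be quasi-projective. In both cases $U$ contains no complete curve, and hence no complete subvariety of positive dimension.

\begin{Lem}\label{Lem: devissage}
We have $H^i(U,\mathcal F)=0$ for every coherent sheaf $\mathcal F$ and every $i\geq n$. A homomorphism $\mathcal F'\to\mathcal F$ of coherent sheaves which is surjective at the generic point induces a surjection $H^{n-1}(U,\mathcal F')\to H^{n-1}(U,\mathcal F)$.
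\end{Lem}

\begin{proof}
Lichtenbaum's theorem \cite{Kl} says that a separated scheme of finite type of dimension $d$, with no complete component of dimension $d$, has cohomological dimension less than $d$. This gives the first assertion. It also shows that $H^{n-1}(U,-)$ vanishes on coherent sheaves whose support is not all of $U$. Now factor $\mathcal F'\to\mathcal F$ through its image, and use the vanishing of $H^n$ of the kernel and of $H^{n-1}$ of the cokernel.
\end{proof}

\begin{Prop}\label{Prop: ideal}
Every nonzero coherent ideal sheaf $\mathcal I\subset\cO_U$ contains a nonzero coherent ideal sheaf $\mathcal I'$ with $H^{n-1}(U,\mathcal I')=0$.
\end{Prop}

\begin{proof}
By Chow's lemma in the form of \cite[Corollaire 5.7.14]{RG}, the blow-up of $U$ along some nonzero ideal is quasi-projective. Blow up the inverse image of $\mathcal I$, and then resolve the singularities by further blow-ups. A composition of blow-ups is a blow-up \cite[Lemme 5.1.4]{RG}. So we get a nonzero ideal $\mathcal J_0$ whose blow-up
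\[
\pi\,\colon\, Y\,\longrightarrow\, U
\]
is smooth and quasi-projective, with $\mathcal I\cdot\cO_Y$ invertible. Then $\pi$ is also the blow-up of $\mathcal J:=\mathcal I\mathcal J_0$. Put $\mathcal L:=\mathcal J^m\cdot\cO_Y$, which is a line bundle. For large $m$ we have
\begin{equation}\label{eq: direct image}
\pi_*\mathcal L\,=\,\mathcal J^m\qquad\text{and}\qquad R^i\pi_*\mathcal L\,=\,0\quad(i>0)
\end{equation}
(see \cite[Lemma 5.4.24]{La}). We will show that $\mathcal I':=\mathcal J^m$ has the required property.

Write $Y=X\setminus D$, with $X$ smooth and projective and $D$ a reduced divisor. By Lemma \ref{Lem: two cases}, the morphism $\pi$ is as in \eqref{eq: setting}. Choose very ample divisors $H_1,\ldots,H_{n-2}$ that cut out a good surface $S$. By Theorem \ref{Thm: positivity} and Proposition \ref{Prop: affine image}, the closed subvariety $\pi(S\cap Y)$ of $U$ is affine.

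Each $Y_a:=Y\setminus H_a$ is affine, being the complement of a Cartier divisor in the affine variety $X\setminus H_a$. For $0\leq p\leq n-3$, let $\mathcal C^p$ be the direct sum, over $a_0<\cdots<a_p$, of the direct images on $Y$ of the restrictions of $\mathcal L$ to $Y_{a_0}\cap\cdots\cap Y_{a_p}$. Local equations of the $H_a$ form a regular sequence along $S$. So the augmented \v{C}ech complex gives an exact sequence
\begin{equation}\label{eq: Cech}
0\,\longrightarrow\,\mathcal L\,\longrightarrow\,\mathcal C^0\,\longrightarrow\,\cdots\,\longrightarrow\,\mathcal C^{n-3}\,\longrightarrow\,\mathcal Q\,\longrightarrow\,0,
\end{equation}
where $\mathcal Q$ is quasi-coherent and supported on $S\cap Y$.

A morphism from an affine scheme to a separated scheme is affine. Therefore
\[
R^i\pi_*\mathcal C^p\,=\,0\qquad\text{and}\qquad H^i(U,\pi_*\mathcal C^p)\,=\,0\qquad(i>0).
\]
Split \eqref{eq: Cech} into short exact sequences. Starting from \eqref{eq: direct image}, we see inductively that all the sheaves in them have vanishing higher direct images. So
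\begin{equation}\label{eq: resolution}
0\,\longrightarrow\,\mathcal J^m\,\longrightarrow\,\pi_*\mathcal C^0\,\longrightarrow\,\cdots\,\longrightarrow\,\pi_*\mathcal C^{n-3}\,\longrightarrow\,\pi_*\mathcal Q\,\longrightarrow\,0
\end{equation}
is exact. The sheaf $\pi_*\mathcal Q$ is the union of its coherent subsheaves, and each of these lives on an infinitesimal thickening of $\pi(S\cap Y)$. Such a thickening is affine, so $\pi_*\mathcal Q$ has no higher cohomology either. Thus \eqref{eq: resolution} is an acyclic resolution of $\mathcal J^m$ in degrees $0,\ldots,n-2$, and $H^{n-1}(U,\mathcal J^m)=0$.
\end{proof}

\begin{Thm}\label{Thm: cd}
Let $U$ be a variety of dimension $n\geq3$ which is Stein or satisfies Artin vanishing. Then
\[
\cd(U)\,\leq\, n-2 .
\]
\end{Thm}

\begin{proof}
Let $\mathcal F$ be a coherent sheaf on $U$. Choose a nonempty affine open subset $U_0$, and sections $s_1,\ldots,s_N$ that generate $\mathcal F|_{U_0}$. If $\mathcal I$ is a sufficiently high power of the ideal of $U\setminus U_0$, then each $s_i$ extends to a homomorphism $\mathcal I\to\mathcal F$. Take $\mathcal I'\subset\mathcal I$ as in Proposition \ref{Prop: ideal}. The resulting homomorphism $(\mathcal I')^{\oplus N}\to\mathcal F$ is surjective at the generic point. By Lemma \ref{Lem: devissage}, we have $H^i(U,\mathcal F)=0$ for all $i\geq n-1$.
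\end{proof}

\subsection{The field of formal rational functions}

We return to the setting of Section \ref{section: positivity}. Let $\widehat X$ be the formal completion of $X$ along $D$, and let $K(\widehat X)$ be its ring of formal rational functions \cite{HM}. It contains the field $\CC(X)$.

\begin{Lem}\label{Lem: growth}
For every line bundle $\mathcal L$ on $\widehat X$, we have $\dim H^0(\widehat X,\mathcal L^k)=O(k^n)$ as $k\to\infty$.
\end{Lem}

\begin{proof}
Fix a very ample divisor $H$, and take $G$ as in Theorem \ref{Thm: positivity} with all $H_j=H$. By the degree of a line bundle $\mathcal N$ on $D_i$ we mean $e=\mathcal N\cdot H^{n-2}$. A nonzero section of $\mathcal N$ has multiplicity at most $e$ at a given smooth point of $D_i$. So $H^0(D_i,\mathcal N)$ vanishes if $e<0$, and its dimension is at most $(e+1)^{n-1}$ otherwise.

Let $N$ be the sum of the coefficients of $G$. Choose divisors $G_m$, for $m\geq0$, such that
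\[
G_0\,=\,0,\qquad G_{m+1}\,=\,G_m+D_{i(m)},\qquad G_{m+N}\,=\,G_m+G .
\]
The subspaces $H^0(\widehat X,\mathcal L^k(-G_m))$ form a decreasing filtration of $H^0(\widehat X,\mathcal L^k)$ with zero intersection. Its $m$-th graded piece embeds in the space of sections of $\mathcal L^k(-G_m)|_{D_{i(m)}}$. Since $G\cdot D_i\cdot H^{n-2}\geq1$ for all $i$, there is a positive integer $c$ such that this line bundle has degree at most $ck-\lfloor m/N\rfloor$ for all $k\geq1$ and $m\geq0$. So at most $N(ck+1)$ graded pieces are nonzero, and each has dimension at most $(ck+1)^{n-1}$.
\end{proof}

\begin{Thm}\label{Thm: G3}
Assume that $X\setminus D$ has an admissible map as in \eqref{eq: setting}; for example, let it be holomorphically convex with Remmert reduction of dimension at least three. Then $K(\widehat X)=\CC(X)$.
\end{Thm}

\begin{proof}
We use the following theorem of B\u{a}descu and Schneider \cite[Theorem 9.21]{Ba}. If $h^{-1}(D)$ is connected for every proper surjective morphism $h\colon X'\to X$ from a variety, then $K(\widehat X)$ is a field in which $\CC(X)$ is algebraically closed.

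To check the hypothesis, we may assume that $X'$ is smooth and projective and that $h$ is generically finite, by Stein factorization and resolution of singularities. The pair $(X',h^{-1}(D))$ with the map $\pi\circ h$ satisfies \eqref{eq: setting}. A good surface in $X'$ meets every component of $h^{-1}(D)$, and its intersection with $h^{-1}(D)$ is connected by Proposition \ref{Prop: surface}(1). So $h^{-1}(D)$ is connected.

It remains to show that every $\xi\in K(\widehat X)$ is algebraic over $\CC(X)$. We argue as in \cite[\S6]{Ha1}. The local rings of $\widehat X$ are regular, so $\xi=s/t$ for sections $s$ and $t\neq0$ of a line bundle $\mathcal M$ on $\widehat X$. Choose sections $a_0,\ldots,a_n$ of a very ample line bundle $\cO_X(H)$ such that the $a_i/a_0$ form a transcendence basis of $\CC(X)$. There are $\binom{k+n+1}{n+1}$ monomials of degree $k$ in the sections
\[
sa_0,\ ta_0,\ ta_1,\ \ldots,\ ta_n
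\]
of $\mathcal M(H)$. By Lemma \ref{Lem: growth}, they are linearly dependent for large $k$. Dividing a relation by $(ta_0)^k$, we get a nontrivial polynomial relation between $\xi$ and $a_1/a_0,\ldots,a_n/a_0$. This completes the proof.
\end{proof}

\section{Examples}\label{section: examples}

\subsection{Products of Serre's surface}

We recall Serre's example from \cite[Chapter VI, \S3]{Ha2}. Let $E$ be an elliptic curve, and let $P\to E$ be the ruled surface of the nonsplit extension of $\cO_E$ by $\cO_E$. It has a section $C_0$ with trivial normal bundle. The surface
\[
W\,:=\,P\setminus C_0
\]
is biholomorphic to $(\CC^*)^2$, and it has no nonconstant regular function. The morphism $W\to E$ is affine, so $\cd(W)=1$.

\begin{Cor}\label{Cor: maximum}
Let $c(n)$ be the largest cohomological dimension of a Stein variety of dimension $n$. Then $c(n)=\lfloor n/2\rfloor$ for $1\leq n\leq4$, and $\lfloor n/2\rfloor\leq c(n)\leq n-2$ for $n\geq5$.
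\end{Cor}

\begin{proof}
Put $k=\lfloor n/2\rfloor$. The variety $W^k\times\mathbb A^{n-2k}$ is Stein, and its cohomological dimension is at least $k$ by the K\"unneth formula. The upper bounds are Lichtenbaum's theorem for $n\leq2$ and Theorem \ref{Thm: cd} for $n\geq3$.
\end{proof}

\begin{Prop}\label{Prop: dimension two}
For every $n\geq3$, the conclusions of Theorem \ref{Thm: positivity} and Theorem \ref{Thm: G3} both fail for some holomorphically convex $X\setminus D$ whose Remmert reduction has dimension two.
\end{Prop}

\begin{proof}
Take $X=P\times\PP^{n-2}$ and $D=C_0\times\PP^{n-2}$. The Remmert reduction of $X\setminus D$ is $W$. The normal bundle of $D$ is trivial, so there is no divisor $G$ as in Theorem \ref{Thm: positivity}.

Let $L$ be an ample line bundle on $P$. For every $m\geq 0$, the line bundle $L(-mC_0)|_{C_0}\cong L|_{C_0}$ has $H^0\neq0$ and $H^1=0$. So the formal sections of $L$ along $C_0$ form a space of infinite dimension, and the same holds for the pullback of $L$ to $\widehat X$. Suppose that $K(\widehat X)=\CC(X)$. Then each of these sections is a rational section on $X$ which is regular near $D$. Its polar divisor is empty, because $W\times\PP^{n-2}$ contains no complete divisor. We get an infinite-dimensional space of sections of a line bundle on the projective variety $X$, which is impossible.
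\end{proof}

\subsection{Complete intersections that are not affine}

The following construction uses vector bundles over $W$, as do the examples in \cite{Ne} and \cite[Example 3.11]{HP}.

Let $n\geq3$, put $k=n-2$, and let $L$ be a very ample line bundle on $P$. Consider the bundle of rank one quotients
\[
p\,\colon\, X\,:=\,\PP(\cO_P^{\oplus k}\oplus L)\,\longrightarrow\, P .
\]
Denote the classes of $\cO_X(1)$ and $p^*L$ by $\zeta$ and $\ell$. The divisor $D_1:=\PP(\cO_P^{\oplus k})=P\times\PP^{k-1}$ has class $\zeta-\ell$, and $X\setminus D_1$ is the total space of $L^{\oplus k}$. Put $D_2:=p^{-1}(C_0)$. Then
\[
U\,:=\,X\setminus(D_1\cup D_2)
\]
is the total space of a vector bundle on $W$, so it is Stein. The class $H:=k\zeta+\ell$ is very ample, because $\cO_P^{\oplus k}\oplus L$ is globally generated.

\begin{Prop}\label{Prop: threefold sections}
For every $m\geq1$, the intersection of $U$ with a general complete intersection $T$ of $n-3$ members of $|mH|$ is not affine.
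\end{Prop}

\begin{proof}
By Bertini's theorems, the threefold $T$, the surface $T\cap D_1$ and the curve $\Gamma:=T\cap D_1\cap D_2$ are smooth and irreducible. We have $D_2\cdot\Gamma=0$, because $C_0$ has trivial normal bundle. On $D_1\cap D_2=C_0\times\PP^{k-1}$ we have $\zeta^k=0$, $\ell^2=0$ and $\zeta^{k-1}\ell=L\cdot C_0$. Computing on this variety,
\[
D_1\cdot\Gamma\,=\,m^{k-1}(\zeta-\ell)(k\zeta+\ell)^{k-1}\,=\,-\,m^{k-1}k^{k-2}\,(L\cdot C_0)\,<\,0 .
\]

Suppose that a regular function on $T\cap U$ has a pole of order $i>0$ along $T\cap D_1$. For some $j$, it is a section of $\cO_T(iD_1+jD_2)$ whose restriction to $T\cap D_1$ is nonzero. Divide this restriction by the largest possible power of the equation of $\Gamma$. We get a nonzero section of $\cO_\Gamma(iD_1+j'D_2)$ for some $j'$. This is impossible, because the degree $i\,(D_1\cdot\Gamma)$ is negative.

Hence all regular functions on $T\cap U$ extend to the strictly larger variety $T\setminus D_2$. If $T\cap U$ were affine, its identity map would extend to a morphism $T\setminus D_2\to T\cap U$. By separatedness, the dense open subset $T\cap U$ would then be closed in $T\setminus D_2$, which is a contradiction.
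\end{proof}

\begin{Rem}
In Corollary \ref{Cor: affine sections}, it is not enough that the linear systems are base point free and embed $U$. Take $k=1$ above. The system $|\zeta|$ maps $X$ onto the projective cone over $P$, and it embeds $X\setminus D_1$. A general member of $|\zeta|$ is the graph of a section of $L$, so it meets $U$ in a copy of $W$, which is not affine. Here $\zeta$ lies on the boundary of the ample cone, where the two-sided variation in the proof of Lemma \ref{Lem: flat} is not available.
\end{Rem}

\end{document}
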